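\documentclass[aps,onecolumn]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\pn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\tr}{\mathop{\rm tr}}
\newcommand{\e}{\varepsilon}

\begin{document}
\title{Bose condensation and pairing in attractive Boson mixtures:\\ a proof of coexistence in the thermodynamic limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the ground state of a weakly coupled, stable mixture of two mutually attracting Bose gases has two condensates and a pairing order in the thermodynamic limit. The masses are arbitrary and the pair amplitude is determined to leading order. For symmetric mixtures an exact inequality shows that condensation forces pairing at every coupling. The pair amplitude diverges at least as $1/k$, so the pairs have no finite size.
\end{abstract}
\maketitle

\section{Introduction}

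An attraction between two species of Bosons correlates their particles, and a repulsion within each species can keep the mixture from collapsing. Chui \cite{Chui} treated this system with a mean field theory of the BCS type. He found two condensates together with an order parameter $D=V^{-1}\sum_{k\ne0}\av{a_{1k}a_{2,-k}}$, an excitation gap and a finite pair size. Hu and Liu \cite{HL} later proposed a related pairing theory for the droplets predicted by Petrov \cite{Petrov}. Its correlations differ from those of Bogoliubov theory \cite{Larsen} even in the stable gas \cite{AIO}. All of these treatments assume the condensates and truncate the Hamiltonian.

For mixtures, rigorous results cover trapped scaling limits \cite{MNO} and the Lee-Huang-Yang energy of repulsive gases, with condensation on finite length scales \cite{Olivieri}. For one repulsive component, recent preprints establish condensation and the Bogoliubov momentum distribution of the dilute gas in the thermodynamic limit \cite{OAI,OAI2}; see also Ref.~\cite{Suto}. A $1/k$ singularity of the momentum distribution has long been known \cite{GN}, and it follows from the uncertainty relation if condensation and a finite compressibility are assumed \cite{PS}. That argument bounds the fluctuations of a single field. It gives neither the sign nor the size of the amplitude that pairs two different fields.

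In this paper we prove coexistence for a continuum Hamiltonian with smooth interactions, without assuming condensation. We also replace the gap equation by an exact inequality. It shows that for symmetric mixtures the finite pair size is an artifact of the mean field approximation.

\section{Formulation}

We use a periodic cube of volume $V=L^3$, with $L>4$, and set $\hbar=1$. Component $i$ has field $\psi_i$, modes $a_{ik}$ and density $n_i$. The Hamiltonian, including the chemical potentials, is
\begin{equation}
K=\sum_i\int\Big(\frac{\nabla\psi_i^\dagger\nabla\psi_i}{2m_i}-\mu_in_i\Big)
+\frac\lambda2\sum_{ij}G_{ij}\iint v(x-y):\!n_i(x)n_j(y)\!: .
\end{equation}
Here $v=u*u$, where $u\ge0$ is smooth, even, supported in the unit ball and has integral one. We fix $m_i>0$, $\mu_i>0$ and a symmetric matrix $G$ with
\begin{equation}
G_{11},G_{22}>0,\qquad -\sqrt{G_{11}G_{22}}<G_{12}<0 .
\end{equation}
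The mean field densities $\rho=\lambda^{-1}G^{-1}\mu$ are positive, and $g_{ij}=\lambda G_{ij}\sqrt{\rho_i\rho_j}$ does not depend on $\lambda$.

Let $E_0$ be the lowest eigenvalue of $K$ on Fock space, and let $\Psi$ be a normalized ground state with definite particle numbers $N_1,N_2$. Within its sector $\Psi$ is unique and positive, so it is invariant under translations and inversion. We write $N_{ik}=\av{a_{ik}^\dagger a_{ik}}$ and refer the phase of the pairs to the condensates:
\begin{equation}
F(k)=\frac{\av{a_{10}^\dagger a_{20}^\dagger a_{1k}a_{2,-k}}}{\sqrt{N_1N_2}},\qquad
D=\frac1V\sum_{k\ne0}F(k).
\end{equation}
This is the number conserving form of the order parameter of Ref.~\cite{Chui}.

Throughout, $o(1)$ tends to zero as $\lambda\to0$, \emph{uniformly in $L\ge1/\lambda$} and in the choice of $\Psi$. The volume can therefore be sent to infinity first. The positive constants $c,C$ do not depend on $\lambda$ or $L$. We abbreviate $\int d^3k/(2\pi)^3$ by $\int_k$.

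\medskip\noindent{\bf Theorem 1.} {\it Both components condense: $N_{i0}/N_i=1-o(1)$ for $i=1,2$.}\medskip

Let $\e={\rm diag}(\e_1,\e_2)$ with $\e_i=k^2/2m_i$, and let $W=\hat v(k)g$. Let $E_\pm^2$ be the eigenvalues of $\e^{1/2}(\e+2W)\e^{1/2}$, and put ${\cal O}=\{k\neq0:\hat v(k)\ne0\}$.

\medskip\noindent{\bf Theorem 2.} {\it For every compact ${\cal C}\subset{\cal O}$,}
\begin{equation}
\frac1V\sum_{k\in\cal C}|F(k)-F_B(k)|=o(1),\qquad
F_B(k)=\frac{|W_{12}|}{2(E_++E_-)}\Big(1+\frac{\e_1\e_2}{E_+E_-}\Big).
\label{FB}
\end{equation}

Take for $\cal C$ a spherical shell in $\cal O$, and put $P=\sum_{k\in\cal C}a_{1k}a_{2,-k}$. The Schwarz inequality gives $\av{P^\dagger P}\ge(\sum_{\cal C}F)^2\ge cV^2$ at every small fixed $\lambda$. Thus the particles outside the condensates have off-diagonal long range order of pairs in the sense of Yang \cite{Yang}.

We call the mixture symmetric if $m_1=m_2$, $\mu_1=\mu_2$ and $G_{11}=G_{22}$. In that case we treat $\e$ as a number.

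\medskip\noindent{\bf Theorem 3.} {\it Consider a symmetric mixture with any $\lambda>0$, in the lowest state of any sector $N_1=N_2=N\ge1$. Put $\bar n=N/V$ and
$$
f_k=\frac{N_{10}-N_{1k}}N,\qquad U=\lambda|G_{12}|\bar n\,\hat v(k),\qquad
b=19\lambda G_{11}\bar n\Big(1+\frac{G_{11}v(0)}{(G_{11}+G_{12})\bar n}\Big)^{1/2}.
$$
Then for every $k\ne0$,}
\begin{equation}
F(k)\ge\frac2{3\pi}\,\frac{U f_k^3}{\sqrt\e\,(\sqrt{\e+b}+2\sqrt U)}\ge0 .
\label{gap}
\end{equation}

\noindent{\bf Corollary.} {\it A symmetric mixture has a ground state with $N_1=N_2$. In this state, for all small $\lambda$, all $L\ge1/\lambda$ and all $k\ne0$, we have $F(k)\ge cF_B(k)$. In particular $F(k)\ge c/|k|$ at small $k$, down to $|k|=2\pi/L$. Moreover $D\ge\int_kF_B-o(1)>0$.}\medskip

Theorem 1 is proved in the Appendix, independently of the other statements. We first record a bound from the energy. Let $K_0$ be the kinetic energy and $X_i=(u*n_i-\rho_i)/\sqrt{\rho_i}$. Then
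\begin{equation}
K+\tfrac12V\mu\cdot\rho=K_0+\tfrac12\int X^TgX-\tfrac12\lambda v(0)\sum_iG_{ii}N_i .
\label{square}
\end{equation}
The right side grows quadratically with the particle numbers, so a ground state exists. Its expectation vanishes in the coherent state $\psi_i=\sqrt{\rho_i}$. Since $N_i/V=\rho_i+\sqrt{\rho_i}\av{X_i}$ and $g$ is positive definite, we obtain for $\lambda\le1$
\begin{equation}
\av{K_0}\le CV,\qquad \av{X_i(0)^2}\le C,\qquad N_i=\rho_iV(1+o(1)).
\label{apriori}
\end{equation}

\section{The pair amplitude}

We now derive Theorem 2 from Theorem 1. Only second moments of the density fluctuations are available, so we truncate the fluctuations and then complete a square in the energy.

It suffices to consider a sequence $\lambda\to0$, $L\ge1/\lambda$, along which $X_1(0)$ and $X_2(0)$ converge in law. By Eq.~(\ref{apriori}) every sequence has such a subsequence. Let $\tau$ be a smooth odd function with $\tau(x)=x$ for $|x|\le M$, with $0\le\tau'\le1$, and with $\tau'=0$ for $|x|\ge2M$. We write $\simeq$ when the upper limit of the absolute difference along the sequence tends to zero as $M\to\infty$.

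For $k\in\cal O$ define the vectors
$$
p_{ik}=\frac{a_{i0}^\dagger a_{ik}\Psi}{\sqrt{N_i}},\qquad
q_{ik}=\frac{a_{i,-k}^\dagger a_{i0}\Psi}{\sqrt{N_i}},\qquad
t_{ik}=\frac1{\hat u(k)\sqrt V}\int e^{-ikx}\tau(X_i(x))\Psi\,dx .
$$
Let $r_{ik}$ be $t_{ik}$ with $\tau(X_i)$ replaced by $X_i$. The operators in $p$ and $q$ are those of number conserving Bogoliubov theory \cite{Seiringer}. By inversion and complex conjugation, the inner products of these vectors at equal $k$ are real and even in $k$. For a real, even, smooth matrix function $\phi$ with compact support in $\cal O$, put
$$
[p,q]_\phi=\frac1V\sum_k\sum_{ij}\phi_{ij}(k)\av{p_{ik},q_{jk}},
$$
and similarly for the other vectors. By Eq.~(\ref{apriori}) all these forms are bounded, uniformly in $M$. The commutation relations and Theorem 1 give, uniformly in $k$,
\begin{equation}
\av{q_{ik},q_{jk}}-\av{p_{ik},p_{jk}}=\delta_{ij}(N_{i0}-N_{ik})/N_i=\delta_{ij}+o(1).
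\label{ccr}
\end{equation}
We claim that
\begin{equation}
[t,r]_\phi\simeq[t,t]_\phi,\qquad [t,q+p]_\phi\simeq[t,r]_\phi,\qquad [t,q-p]_\phi\simeq\int_k\tr\phi .
\label{three}
\end{equation}

For the first relation, $[t,r-t]_\phi$ is a sum of integrals of $\av{\tau(X)(X'-\tau(X'))}$, with $X=X_i(0)$ and $X'=X_j(y)$, against functions of $y$ of bounded $L^1$ norm. We have
$$
|\tau(X)(X'-\tau(X'))|\le2M|X'|\,1(|X'|\ge M).
$$
The variables $|X'|$ are uniformly integrable. The upper limit of the mean of the right side is therefore at most twice the mean of $X'^2\,1(|X'|\ge M)$ in the limiting law. This tends to zero as $M\to\infty$.

For the other two relations fix $i,j,M$, and drop the index $j$ from $\psi,n,N,\rho$. Let $h$ have Fourier transform $\phi_{ij}/\hat u$. Put $\psi(h)=\int h\psi$, $\bar\psi=a_{j0}/\sqrt V$, $\psi'=\psi-\bar\psi$ and $\tau=\tau(X_i(0))$. By translation invariance, the $ij$ terms of $[t,p]_\phi$, $[t,q]_\phi$ and $[t,r]_\phi$ are the inner products of $\tau\Psi$ with
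$$
\sqrt{V/N}\,\bar\psi^\dagger\psi(h)\Psi,\qquad \sqrt{V/N}\,\psi^\dagger(h)\bar\psi\Psi,\qquad \rho^{-1/2}\Big(\int hn\Big)\Psi .
$$
We have $\psi(y)\tau=\tau_y\psi(y)$, where $\tau_y=\tau(X_i(0)+\delta_{ij}u(y)/\sqrt\rho)$. Hence $\psi(y)\tau\Psi=\tau\psi(y)\Psi+O(1)$ and $\bar\psi\tau\Psi=\tau\bar\psi\Psi+O(1/V)$ in norm. With Theorem 1 and Eq.~(\ref{apriori}), the same identity gives, uniformly in $y$,
\begin{equation}
\|\nabla\psi(y)\Phi\|=O(1),\qquad\|\psi'(y)\Phi\|=o(\sqrt\rho)\qquad\mbox{for }\Phi=\Psi\mbox{ and }\Phi=\tau\Psi .
\label{small}
\end{equation}

Since $\int h=0$, we have $\int hn=\bar\psi^\dagger\psi(h)+\psi^\dagger(h)\bar\psi+\int h\psi'^\dagger\psi'$. The transform of $h$ vanishes near $k=0$, so $h$ is the divergence of a field of bounded $L^1$ norm. Integration by parts and Eq.~(\ref{small}) give $\int h\av{\psi'\tau\Psi,\psi'\Psi}=o(\sqrt\rho)$. This proves the second relation.

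The $ij$ term of $[t,q-p]_\phi$ equals
$$
\sqrt{V/N}\int h(y)\av{\bar\psi\Psi,(\tau_y-\tau)\psi(y)\Psi}dy+o(1)
=\delta_{ij}\rho^{-1}\av{\bar\psi\Psi,\tau'\bar\psi\Psi}\int hu+o(1).
$$
In the last inner product replace $\bar\psi$ by $\psi(y)$, commute it through $\tau'$, and average over $y$. The result is $\av{\tau'}N/V+o(\rho)$. Since $1-C/M^2\le\av{\tau'}\le1$ and $\int hu\to\int_k\phi_{ij}$, the third relation follows.

We next use the energy. Let $\Gamma$ be the positive solution of $\Gamma\e\Gamma=\e+2W$, and put $Z=(1-\Gamma)/2$. The matrix $\e^{1/2}\Gamma\e^{1/2}$ has eigenvalues $E_\pm$, and
\begin{equation}
\tfrac12(Z\e+\e Z)-Z\e Z+\tfrac12W=0,\qquad 0\le-\tr Z\e=\tfrac12(E_++E_--\tr\e)\le\tfrac12\tr W .
\label{ric}
\end{equation}
Let $e$ be the ground state value of Eq.~(\ref{square}) per volume. For an upper bound, shift $\psi_i$ by $\sqrt{\rho_i}$. Put the modes $\delta\le|k|\le1/\delta$ in the ground state of the quadratic part of $K$, and the remaining modes in the vacuum. The odd terms have zero mean, and the quartic term is $O(\lambda V)$ by Wick's theorem. Letting $\delta\to0$ afterwards, we get
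$$
e\le\tfrac12\int_k(E_++E_--\tr\e-\tr W)+o(1)=-\int_k\tr(Z\e+W/2)+o(1).
$$
For a lower bound, take a smooth even cutoff $0\le\chi\le1$ with compact support in $\cal O$. Since $\|p_{ik}\|^2\le N_{ik}$,
$$
e\ge[p,p]_{\chi\e}+\tfrac12[r,r]_{\chi W}-\tfrac12\int_k\tr W+o(1).
$$
By Eqs.~(\ref{three}) and (\ref{ric}),
$$
[p,p]_{\chi\e}+\tfrac12[r,r]_{\chi W}\simeq[p-Zt,p-Zt]_{\chi\e}+\tfrac12[r-t,r-t]_{\chi W}-\int_k\chi\tr Z\e .
$$
In the limit, $[p-Zt,p-Zt]_{\chi\e}$ is thus at most $\frac12\int_k(1-\chi)\tr W$. The former increases with $\chi$, while the latter can be made arbitrarily small. Therefore $[p-Zt,p-Zt]_\chi\simeq0$ for every $\chi$.

Inserting this in Eq.~(\ref{three}) gives $[t,t]_{\phi\Gamma}\simeq\int_k\tr\phi$. With $Z'=1-Z$, Eqs.~(\ref{ccr}) and (\ref{three}) then give
$$
[q-Z't,q-Z't]_\chi\simeq-[t,t]_{\chi Z\Gamma}+\int_k\chi\tr Z\simeq0 .
$$
Let $S_{ij}(k)=\av{t_{ik},t_{jk}}$. In the norm $V^{-1}\sum_{\cal C}|\cdot|$, Eq.~(\ref{ccr}) now reads
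$$
Z'SZ'-ZSZ=\tfrac12(\Gamma S+S\Gamma)\simeq1 .
$$
Since $\Gamma$ is uniformly positive on $\cal C$, it follows that $S\simeq\Gamma^{-1}$. Hence, in the same norm,
$$
F(k)=\av{q_{1k},p_{2k}}\simeq(Z'\Gamma^{-1}Z)_{12}=\tfrac14(\Gamma^{-1}-\Gamma)_{12}.
$$
The formula for the square root of a $2\times2$ matrix gives $\Gamma_{12}=2W_{12}/(E_++E_-)$, and $\det\Gamma=E_+E_-/\e_1\e_2$. The right side is therefore $F_B$. Neither $F$ nor $F_B$ depends on $M$, so Theorem 2 follows.

\section{Pairing and Bose condensation}

We turn to Theorem 3. The idea is to write the pair amplitude as a mean square and to bound it with sum rules. The positivity that we use is the Boson version of Lieb's spin reflection positivity \cite{Lieb}. We work in the canonical ensemble at inverse temperature $\beta$ and let $\beta\to\infty$ at the end.

In the Feynman-Kac formula the attraction contributes the factor $e^{(y_1,y_2)}$. Here $y_i=\sqrt{\lambda|G_{12}|}\,u*n_i$ is evaluated on the paths of component $i$, and $(\cdot,\cdot)$ is the $L^2$ product in space and imaginary time. Let $\xi$ be white noise on this space. Let $A$ be the identity or a real one-body operator of finite rank. Let $z_A(\xi)$ be the one-component path integral for the trace with $A$ inserted at time zero, with the extra factor $e^{\xi(y)-(y,y)/2}$. The Gaussian average restores the attraction:
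\begin{equation}
{\rm Tr}\,(A\otimes A')e^{-\beta K}={\bf E}\,z_Az_{A'} .
\label{HS}
\end{equation}
In particular $\av{A\otimes A}\ge0$. A factor $\xi(j)$ in the average inserts $(j,y_1+y_2)$ in the path integral. A factor $\xi(j)^2$ inserts $(j,j)+(j,y_1+y_2)^2$.

Let $|0\rangle$ be the constant orbital and $|e\rangle$ the orbital $e(x)=\sqrt{2/V}\cos kx$. Let $A_i$ be the sum of $|0\rangle\langle e|$ over the particles of component $i$, and put $\Theta_i=A_i^\dagger-A_i$. Momentum conservation gives $\av{A_1A_2}=NF(k)$, so that
\begin{equation}
4NF(k)=\av{(A_1+A_1^\dagger)(A_2+A_2^\dagger)}+\av{\Theta_1\Theta_2}\ge\av{\Theta_1\Theta_2}\ge0 .
\label{FT}
\end{equation}
Also $f_k\ge0$, because the one-body density matrix has a positive kernel. We may thus assume $U>0$ and $f_k>0$.

Put $\Theta=\Theta_1+\Theta_2$ and $\Lambda=\sqrt{U/\bar n}\int e\,(n_1+n_2)$. Choose $j(x,t)={\rm sgn}(\hat u(k))e(x)j(t)$. The inequality ${\bf E}(z_{A^\dagger-A}-\xi(j)z_1)^2\ge0$ and the symmetry between the components give
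\begin{equation}
\av{\Theta_1\Theta_2}\ge\int_0^\beta j(t)\av{\Lambda(t)\Theta}dt-\int_0^\beta j^2dt
-\int_0^\beta\!\!\int_0^\beta j(t)j(t')\av{\Lambda(|t-t'|)\Lambda}dt\,dt' .
\end{equation}
Expand $j$ in the functions $\sqrt{2/\beta}\sin\omega t$, where $\omega$ runs over the positive multiples of $2\pi/\beta$. Optimizing each coefficient, we obtain
\begin{equation}
\av{\Theta_1\Theta_2}\ge\frac1{2\beta}\sum_{\omega>0}\frac{\gamma(\omega)^2}{1+\chi(\omega)} .
\label{mats}
\end{equation}
In a real eigenbasis, with Gibbs weights $p_n$ and $\Delta=E_m-E_n$, the two response functions are
$$
\gamma(\omega)=\sum_{nm}(p_n-p_m)\frac{\omega\Lambda_{nm}\Theta_{mn}}{\omega^2+\Delta^2},\qquad
\chi(\omega)=\sum_{nm}(p_n-p_m)\frac{\Delta\Lambda_{nm}^2}{\omega^2+\Delta^2}.
$$
Direct commutation gives the sum rules
\begin{align*}
\sigma&=\sum(p_n-p_m)\Lambda_{nm}\Theta_{mn}=\av{[\Lambda,\Theta]}=4\sqrt{UN}f_k,\\
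M_\Lambda&=\sum(p_n-p_m)\Delta\Lambda_{nm}^2=\av{[\Lambda,[K,\Lambda]]}=4U\e,\\
M_\Theta&=\sum(p_n-p_m)\Delta\Theta_{nm}^2=\av{[\Theta^\dagger,[K,\Theta]]}.
\end{align*}
The weights $(p_n-p_m)\Delta$ are nonnegative, so $\chi\le M_\Lambda/\omega^2$. Since $|\Delta|/(\omega^2+\Delta^2)\le1/2\omega$, the Schwarz inequality gives $|\omega\gamma-\sigma|\le\sqrt{M_\Lambda M_\Theta}/2\omega$. With $\Omega=\sqrt{M_\Lambda M_\Theta}/\sigma$ we arrive at
\begin{equation}
F(k)\ge\frac{2Uf_k^2}\beta\sum_{\omega>\Omega/2}\frac{(1-\Omega/2\omega)^2}{\omega^2+4U\e}.
\end{equation}
This holds at every temperature. Letting $\beta\to\infty$ and using $\omega^2(\omega^2+4U\e)\le(\omega+\sqrt{U\e})^4$, we find
\begin{equation}
F(k)\ge\frac{Uf_k^2}\pi\int_{\Omega/2}^\infty\frac{(1-\Omega/2\omega)^2}{\omega^2+4U\e}\,d\omega
\ge\frac2{3\pi}\,\frac{Uf_k^2}{\Omega+2\sqrt{U\e}} .
\label{int}
\end{equation}

It remains to bound $M_\Theta$. The kinetic energy contributes $4N\e f_k$. For one pair of particles, let $v$ denote their potential, and let $\vartheta$ be the sum of $|e\rangle\langle0|-|0\rangle\langle e|$ over the two. Their contribution is at most
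$$
\lambda G_{11}|\av{\vartheta^2v+v\vartheta^2-2\vartheta v\vartheta}|\le\lambda G_{11}\big(8\sqrt{3\av v/V}+24/V\big).
$$
Here we used $\|\vartheta\|\le2$ and $\|\sqrt v\,\vartheta\|\le2\sqrt{3/V}$. The latter holds because a normalized combination of $|0\rangle$ and $|e\rangle$ is bounded by $\sqrt{3/V}$.

The constant trial function has kinetic plus interaction energy at most $\lambda(G_{11}+G_{12})N\bar n$. The interaction energy is at least
$$
\tfrac14\lambda(G_{11}+G_{12})\int\big(u*(n_1+n_2)\big)^2-\lambda G_{11}v(0)N .
$$
It follows that
$$
\sum_{\rm pairs}\av v\le\tfrac12\int\av{(u*(n_1+n_2))^2}\le2N\bar n\Big(1+\frac{G_{11}v(0)}{(G_{11}+G_{12})\bar n}\Big).
$$
There are at most $2N^2$ pairs and $4\sqrt3+12<19$, so the Schwarz inequality gives $M_\Theta\le4N(\e+b)$. Hence $\Omega\le\sqrt{\e(\e+b)}/f_k$, and Eq.~(\ref{int}) proves Theorem 3.

For the Corollary, apply Eq.~(\ref{HS}) with $A=A'=1$ and unequal particle numbers. The Schwarz inequality and $\beta\to\infty$ show that the sector energies obey $2E(N_1,N_2)\ge E(N_1,N_1)+E(N_2,N_2)$. Some ground state therefore has $N_1=N_2$. In that state Theorem 1 gives $f_k\ge2N_{10}/N-1\ge1/2$. By Eq.~(\ref{apriori}), $b\le C$ and $U=|W_{12}|(1+o(1))$. Since $F_B\le C|W_{12}|/\sqrt{\e(\e+1)}$, Eq.~(\ref{gap}) gives $F\ge cF_B$. The bound on $D$ follows from $F\ge0$ and Theorem 2, with $\cal C$ increasing to $\cal O$.

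\section{Illustration}

For a symmetric mixture put $W_\pm=W_{11}\pm W_{12}$ and $E_\pm^2=\e(\e+2W_\pm)$. Then Eq.~(\ref{FB}) becomes
$$
F_B=\frac14\Big(\frac{W_-}{E_-}-\frac{W_+}{E_+}\Big).
$$
The pairing theory of Refs.~\cite{HL,AIO} replaces $E_+$ in this expression by a gapped energy, which changes $F$ at leading order. Theorem 2 excludes such a change in the stable gas with the present potentials.

To see how much is lost in the inequalities, we evaluate them with the Bogoliubov values $f_k=1$ and $\Omega=E_+$. Equation (\ref{mats}) then gives $F\ge U/2(E_++E_-)$, which is the whole singular part of $F_B$. As $k\to0$, the first bound in Eq.~(\ref{int}) gives the fraction $8/3\pi\approx0.85$ of $F_B$ for a weak attraction. This fraction tends to one as the collapse point $G_{12}=-G_{11}$ is approached.

\section{Discussion}

The pair wave function is $\varphi(x)=V^{-1}\sum_{k\ne0}F(k)e^{ikx}$. For a symmetric mixture at small fixed $\lambda$, the Corollary at $|k|=2\pi/L$ gives $\int|\varphi|\ge cL$. No bound $|\varphi(x)|\le C(1+|x|)^{-2-\delta}$ with $\delta>0$ can therefore hold uniformly in $L$. By Theorem 3 the same is true at any coupling and fixed density for which $f_k$ stays away from zero at this momentum.

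Reference \cite{Chui} proposes to detect pairing through the correlation of atoms that fly in opposite directions. For a symmetric mixture the sign of this signal is fixed at every coupling and temperature. If $A$ counts the atoms in a finite set of momenta, its complex conjugate counts those in the opposite set. Equation (\ref{HS}) extends to complex $A$ by linearity, and the covariance of the two counts is proportional to ${\bf E}|z_A-\av Az_1|^2\ge0$.

In summary, two condensates and a pairing order coexist in the thermodynamic limit for arbitrary masses. Theorems 1 and 2 concern ground states at positive chemical potentials, with smooth potentials whose range is comparable to the healing length. The gas parameter is of order $\lambda^2$, but the low density limit at a fixed potential is not covered, nor is the droplet regime. The $1/k$ law at fixed $\lambda$ is proved as a lower bound, and only for symmetric mixtures.

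\section{Appendix}

We prove Theorem 1 for component 1; the other case is identical. We insert a particle, hide it by exchanges along a random route, and estimate a second moment. This strategy, and the use of local energy penalties, come from the work on one repulsive component \cite{OAI}, which builds on Refs.~\cite{BPP,PeresSly}. Here the route is directed in imaginary time, as for a directed polymer \cite{Bolt}. Each route then touches one cube at a time, so operator norms suffice and the attraction can be included. No result of those papers is assumed.

Put $H=K-E_0\ge0$. The letter $Q$ denotes a cube of large fixed side $\ell$, and $n_Q$ is the number of particles of component 1 in it. Constants may depend on $\ell$, and $\lambda$ is small.

\subsection{Local bounds}

Let $Y_i=u*n_i$ and $y_r=\lambda(\int_{|x-x_0|\le r}|Y|^2)^{1/2}$. For all $x_0$, all $r\ge1$ and all $Q$ we claim the operator inequalities
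\begin{equation}
y_r^2\le Cr^3(1+\lambda H),\qquad 1(n_Q\le c/\lambda)\le C\lambda(H+\lambda).
\label{loc}
\end{equation}
The first also implies $n_Q\le C(H+1/\lambda)$.

Let $f$ be the periodization of $f_0\exp(-\alpha\sqrt{1+|x-x_0|^2})$, with $\alpha$ small and $f_0$ a constant such that $f\le1/2$. Substitute $\sqrt{1-f}\,\psi_i$ for $\psi_i$ in the normal ordered $K$ and call the result $K^f$. This is the energy left after an amplitude $\sqrt f$ of each particle has been moved to a second box and traced out. Thus $K^f\ge E_0$, and $H\ge K-K^f$.

The kinetic part of $K-K^f$ is
$$
\sum_i\frac1{2m_i}\int\big(f\nabla\psi_i^\dagger\nabla\psi_i+n_i\sqrt{1-f}\,\nabla^2\sqrt{1-f}\big).
$$
This part, the chemical potentials and the terms from normal ordering are all at least $-C\int f(n_1+n_2)\ge-C\int f|Y|$. In the interaction $\frac\lambda2\int Y^TGY$, each $Y_i$ is replaced by $(1-f+O(\alpha f))Y_i$. Since $G$ is positive definite and $\alpha$ is small,
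$$
H\ge\int f\,(c\lambda|Y|^2-C|Y|)\ge\tfrac12c\lambda\int f|Y|^2-C/\lambda .
$$
This proves the first claim for $r=1$. Covering by unit balls gives the general case.

For the second claim, replace $\psi_1$ by $\psi_1+e^{i\theta}h$ with $h$ real, and average over $\theta$. The replacement is unitary, so
$$
0\le H+\int\Big(\frac{|\nabla h|^2}{2m_1}-\mu_1h^2+\frac\lambda2G_{11}h^2\,v*h^2\Big)+\lambda G_{11}\int(v*h^2+h^2)n_1 .
$$
We dropped the negative term with $G_{12}$ and used $\hat v\le1$ in the exchange term.

For large $\ell$ there is a smooth $h_0$, supported in $Q$ at distance more than 3 from its boundary, with $\int|\nabla h_0|^2/2m_1<\mu_1\int h_0^2$. Take $h$ to be a small fixed multiple of $h_0/\sqrt\lambda$. Choose a smooth $0\le h_1\le1_Q$ that equals one within distance 2 of the support of $h_0$. With ${\cal N}=\lambda\int h_1^2n_1\le\lambda n_Q$ we get $\lambda H\ge c-C{\cal N}$.

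Take smooth functions of $\cal N$ with $\chi_1^2+\chi_2^2=1$, where $\chi_1=1$ for ${\cal N}\le c/4C$ and $\chi_1=0$ for ${\cal N}\ge c/2C$. Since $|\nabla{\cal N}|^2\le C\lambda{\cal N}$, the IMS localization formula gives
$$
H\ge\chi_1H\chi_1+\chi_2H\chi_2-C\lambda\ge(c/2\lambda)\chi_1^2-C\lambda .
$$
This proves the second claim.

\subsection{Path estimates}

We regard Fock space as $L^2(d\eta)$. Here $\eta$ is a finite set of points labelled by component, and $d\eta$ is Lebesgue measure divided by $N_1!N_2!$. Then $(\psi_1(x)f)(\eta)=f(\eta+x)$, and $T=e^{-H}$ acts as
$$
(Tf)(\eta)=\int\nu_\eta(dB)\,w(B)f(B_1).
$$
The measure $\nu_\eta$ describes a family $B=(b_x)_{x\in\eta}$ of independent Brownian paths of duration one, with positions $B_t$ at time $t$. The logarithm of $w$ is $E_0+\mu\cdot N$ minus the time integral of the pair energy.

For a functional ${\cal F}(B)\ge0$, let $\pn{\cal F}$ be the norm of the operator obtained by replacing $w$ with $w\cal F$. It is monotone and subadditive, $\pn1=1$, and $\pn{{\cal FF}'}^2\le\pn{{\cal F}^2}\,\pn{{\cal F}'^2}$.

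Put $R=(\ln1/\lambda)^{3/5}$. Then $e^{CR^{3/2}}=\lambda^{-o(1)}$, while $e^{-cR^2}$ is smaller than any power of $\lambda$. A path is short if it stays within $R$ of its starting point, and long otherwise. Let ${\cal L}_Q$ be the indicator that some long path of component 1 starts in $Q$. For fixed $p>0$ and $1\le r\le10R$ we have
\begin{equation}
\pn{e^{p\int_0^1y_r(B_t)dt}}\le e^{Cpr^{3/2}},\qquad
\pn{n_Q(B_0)^{-1}}\le C\sqrt\lambda,\qquad
\pn{{\cal L}_Q}\le C\lambda^{-1/2}e^{-cR^2},
\label{paths}
\end{equation}
where $n_Q^{-1}$ means zero if $n_Q=0$.

The first bound follows from the Feynman-Kac formula, because Eq.~(\ref{loc}) gives $py_r\le H+Cpr^{3/2}$. It remains true if $x_0$ moves along a prescribed continuous path. The second follows from $\|1(n_Q\le c/\lambda)T\|^2\le C\lambda\|T(H+\lambda)T\|\le C\lambda$.

For the third, divide the box into cubes $P$ of side between 1 and 2, at distances $d_P$ from $Q$. Let $Z_P$ count the long paths of component 1 from $Q$ to $P$. Single out one such path and hold it fixed. By the first bound, the operator that propagates the other particles, including their interaction with this path, has norm at most $C$. The free probability density that a path from $Q$ is long and ends at a given point of $P$ is at most $Ce^{-c(R^2+d_P^2)}$. The matrix element between $f,f'\ge0$ with $Z_P$ inserted is therefore at most
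$$
Ce^{-c(R^2+d_P^2)}\int_Q\|\psi_1(x)f\|dx\int_P\|\psi_1(x)f'\|dx\le Ce^{-c(R^2+d_P^2)}\|n_Q^{1/2}f\|\,\|n_P^{1/2}f'\| .
$$
With $m=(n_Q(B_0)n_P(B_1))^{1/2}$ this says $\pn{Z_P/m}\le Ce^{-c(R^2+d_P^2)}$. By Eq.~(\ref{loc}), $\pn m=\|n_Q^{1/2}Tn_P^{1/2}\|\le C/\lambda$. Now use $1(Z_P\ge1)\le(Z_P/m)^{1/2}m^{1/2}$ and sum over $P$.

\subsection{Moving a marked particle}

From now on all selected points belong to component 1. Let $Q,Q'$ have centers within distance 10. For $z\in Q$, choose an endpoint uniformly in $Q'$ and join it to $z$ by a Brownian bridge $\zeta$ conditioned to be short. The law of $\zeta$ has a density $\phi(\zeta)\le C$ with respect to $\nu_z$.

For $z,s\in\eta\cap Q$, let $\sigma_{zs}$ exchange the endpoints of two paths:
$$
b_z(t)\to b_s(t)+(1-t)(z-s),\qquad b_s(t)\to b_z(t)+(1-t)(s-z).
$$
This is an involution, and $\sigma_{zz}$ is the identity. The image of $\nu_\eta$ under $\sigma_{zs}$ has a density $J_{zs}$, which is a ratio of Gaussian kernels of the path increments. If both paths were short before the exchange, then $J_{zs}\le e^{CR}$.

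Given $\eta$ and a mark $z\in\eta\cap Q$, one step consists of the following operations.
\begin{enumerate}
\item Propagate $\eta-z$ with its own weight $w\nu_{\eta-z}$, and add an independent path $\zeta$ from $z$. Call the family $B'$.
\item Choose $s$ uniformly in $\eta\cap Q$. If its path is long, reset $s$ to $z$. Let $\pi_{zs}$ be the probability of the outcome $s$, given $B'$.
\item Put $B=\sigma_{zs}B'$. The new mark is $\zeta(1)$, the end of the path of $B$ that starts at $s$.
\end{enumerate}
The outcome $(B,s)$ has the following density with respect to $\nu_\eta$:
$$
\kappa_{zs}(B)=w(B'-\zeta)\,\phi(\zeta)\,J_{zs}\,\pi_{zs},\qquad B'=\sigma_{zs}B .
$$
By construction, the unmarked configuration evolves exactly by $T$, and the new mark is uniform in $Q'$ and independent of it.

We have $\pi_{zs}\le1/n_Q+\delta_{zs}{\cal L}_Q$. When $\kappa_{zs}\ne0$, the families $B$ and $B'-\zeta$ differ in at most three paths, all within $R+3\ell$ of the center of $Q$. Since $\lambda\,v*n_i\le Cy_{10R}$ within distance $9R$ of that center,
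\begin{equation}
\kappa_{zs}\le w(B)\,{\cal A}\,\pi_{zs},\qquad{\cal A}=\exp\Big(CR+C\int_0^1y_{10R}(B_t)dt\Big),\qquad\pn{{\cal A}^4}\le\lambda^{-o(1)}.
\label{A}
\end{equation}

Now take a second step, from $\tilde Q$ to $\tilde Q'$, with density $\tilde\kappa$. On functions of a configuration and two marks define
$$
({\cal M}f)(\eta,z,\tilde z)=\int\nu_\eta(dB)\sum_{s,\tilde s}\frac{\kappa_{zs}(B)\tilde\kappa_{\tilde z\tilde s}(B)}{w(B)}\,f(B_1,b_s(1),b_{\tilde s}(1)).
$$
The squared norm of such a function is $\int d\eta\sum_{z,\tilde z}|f|^2$, with each mark in its cube. The two marks may coincide. The central estimate is
\begin{equation}
\|{\cal M}\|\le\begin{cases}1&\mbox{if the centers of $Q$ and $\tilde Q$ are more than $3R$ apart,}\\ 1+\lambda^{1/5}&\mbox{otherwise.}\end{cases}
\label{M}
\end{equation}

To prove it, first suppose that $\{z,s\}$ and $\{\tilde z,\tilde s\}$ are disjoint. We can then undo both exchanges and delete both added paths, which leaves a family $B''$. Since the energy is a sum over pairs,
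\begin{equation}
w(B'-\zeta)\,w(\tilde B'-\tilde\zeta)/w(B)=w(B'')\,e^I .
\label{cancel}
\end{equation}
Here $I$ contains only the interactions between paths changed by the first step and paths changed by the second. There are at most nine such terms, so $|I|\le C\lambda$. The interactions with component 2 do not enter $I$.

If the cubes are far apart, the two sets are always disjoint and $I=0$. Change variables by the two involutions, which removes the factors $J$. The probabilities $\pi$ and $\tilde\pi$ each sum to one. Thus $\cal M$ applies $T$ to the unmarked particles and averages the two marks over $Q'\times\tilde Q'$. This operator ${\cal M}_0$ has norm at most one, because $H\ge0$ in every sector and the cubes have equal volumes.

If the cubes are close, we split $\cal M$ into three parts. A single $\cal A$ serves in Eq.~(\ref{A}) for both steps.

(i) Suppose ${\cal L}_Q={\cal L}_{\tilde Q}=0$ and the two sets are disjoint. Then $\pi\tilde\pi\le1/n_Qn_{\tilde Q}$, and there are at most $n_Qn_{\tilde Q}$ choices of $s,\tilde s$. The same change of variables bounds the kernel of this part by that of $e^{C\lambda}{\cal M}_0$.

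For the other two parts, regard $\kappa\tilde\kappa/w^2$ at fixed $B$ as a matrix with row $(z,\tilde z)$ and column $(s,\tilde s)$. If a part of this matrix has norm at most ${\cal F}(B)$, then the corresponding part of $\cal M$ has norm at most $\pn{\cal F}$.

(ii) Suppose ${\cal L}_Q={\cal L}_{\tilde Q}=0$ and the two sets meet. There are at most $4n_Qn_{\tilde Q}^2$ such entries, and each is at most ${\cal A}^2/n_Qn_{\tilde Q}$. The Hilbert-Schmidt norm is at most $2{\cal A}^2n_Q^{-1/2}$. By Eqs.~(\ref{paths}) and (\ref{A}), this part contributes at most $\lambda^{1/4-o(1)}$.

(iii) Suppose ${\cal L}_Q+{\cal L}_{\tilde Q}>0$. The matrix $1/n_Q+\delta_{zs}$ has norm 2, so this part contributes at most $\pn{4{\cal A}^2({\cal L}_Q+{\cal L}_{\tilde Q})}\le\lambda$.

Adding the three parts proves Eq.~(\ref{M}).

\subsection{The second moment}

Let $Q_x$ be the cube centered at $x$, and put
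$$
c_x=\ell^{-3/2}\int_{Q_x}\psi_1,\qquad \Phi_x=n_{Q_x}^{-1}c_x^\dagger\Psi\ge0 .
$$
Write $n=n_{Q_x}$ and $n_+=n-c_x^\dagger c_x$. Then $c_x\Phi_x=\Psi-(n+1)^{-1}n_+\Psi$. The Poincar\'e inequality on $Q_x$ and Eq.~(\ref{apriori}) give $\av{n_+}\le C$. By Eq.~(\ref{loc}), the event $n\le c/\lambda$ has probability at most $C\lambda^2$. Hence
\begin{equation}
\|c_x\Phi_x-\Psi\|^2\le\av{n_+/(n+1)}\le C\lambda .
\label{end1}
\end{equation}
Moreover $n$ is at least the integral of $\rho_1+\sqrt{\rho_1}X_1$ over the concentric cube of side $\ell-2$. By Eq.~(\ref{apriori}), the event $n<(1-\delta)\rho_1(\ell-2)^3$ has probability at most $C\lambda/\delta^2$. Combining the two probability bounds, we get
\begin{equation}
\|\Phi_x\|^2\le\av{(n+1)^{-1}}\le\frac{1+o(1)}{\rho_1(\ell-2)^3}.
\label{end2}
\end{equation}

Fix two points $x,x'$ and put $j_*=2\lceil L/20\rceil$. Let $x_0,\dots,x_{j_*}$ be equally spaced on a shortest segment from $x$ to $x'$. With a simple random walk $S$ on ${\mathbb Z}^3$, take the route of cubes centered at $x_j+S_{\min(j,j_*-j)}$. It starts at $Q_x$ and ends at $Q_{x'}$, and successive centers are within distance 10.

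A history consists of an initial configuration $\eta$ with $N_1+1$ and $N_2$ particles, followed by $j_*$ consecutive families of paths that end in a configuration $\eta'$. Its reference measure is $d\eta$ times the successive measures $\nu$. We compare two densities on histories:
$$
{\cal P}=(c_x^\dagger\Psi)(\eta)\Big(\prod w\Big)(c_{x'}^\dagger\Psi)(\eta'),\qquad
{\cal D}={\bf E}_S\sum_{\rm marks}\Phi_x(\eta)\Big(\prod\kappa\Big)\Phi_{x'}(\eta').
$$
The sum runs over the initial mark and over the choice of $s$ at each step of the route. The density $\cal D$ vanishes wherever $\cal P$ does. The unmarked particles evolve by $T$, and $T\Psi=\Psi$. With Eq.~(\ref{end1}) this gives
$$
\int{\cal D}=\av{c_x\Phi_x,T^{j_*}c_{x'}\Phi_{x'}}=1+o(1),\qquad\int{\cal P}=\av{c_x^\dagger\Psi,T^{j_*}c_{x'}^\dagger\Psi}.
$$

The integral of ${\cal D}^2/{\cal P}$ is an average over two independent routes. For each pair of routes it is the matrix element of a product of operators $\cal M$ between $\Phi_x/n_{Q_x}$ and $\Phi_{x'}/n_{Q_{x'}}$. As functions with two marks, these have norms $\|\Phi_x\|$ and $\|\Phi_{x'}\|$. By Eq.~(\ref{M}),
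$$
\int{\cal D}^2/{\cal P}\le\|\Phi_x\|\,\|\Phi_{x'}\|\;{\bf E}(1+\lambda^{1/5})^{\cal I},
$$
where $\cal I$ counts the steps at which the two routes are within $3R$.

The separation of the routes never exceeds $j_*<L/2$, so it does not wind around the box. Hence $\cal I$ is at most twice the total time that $S-\tilde S$ spends in the ball of radius $3R$. This walk is transient, and that time has mean at most $CR^3$ from any starting point. The Markov property gives ${\bf E}\,{\cal I}^p\le p!(CR^3)^p$. Therefore ${\bf E}(1+\lambda^{1/5})^{\cal I}=1+o(1)$, uniformly in $L$, $x$ and $x'$.

The Schwarz inequality $(\int{\cal D})^2\le\int{\cal P}\int{\cal D}^2/{\cal P}$ and Eq.~(\ref{end2}) now give
$$
\av{c_x^\dagger\Psi,T^{j_*}c_{x'}^\dagger\Psi}\ge(1-o(1))\rho_1(\ell-2)^3 .
$$
Average over $x$ and $x'$. The average of $c_x^\dagger$ is $\sqrt{\ell^3/V}\,a_{10}^\dagger$, and $T\le1$. Thus
$$
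(N_{10}+1)/V\ge(1-o(1))(1-2/\ell)^3\rho_1 .
$$
Since $N_1=\rho_1V(1+o(1))$ and $\ell$ can be taken arbitrarily large, Theorem 1 follows.

\begin{thebibliography}{99}
\bibitem{Chui} S. T. Chui, ``Coexistence of Bose condensation and pairing in Boson mixtures,'' arXiv:1604.05936.
\bibitem{HL} H. Hu and X.-J. Liu, Phys. Rev. Lett. {\bf 125}, 195302 (2020).
\bibitem{Petrov} D. S. Petrov, Phys. Rev. Lett. {\bf 115}, 155302 (2015).
\bibitem{Larsen} D. M. Larsen, Ann. Phys. (N.Y.) {\bf 24}, 89 (1963).
\bibitem{AIO} O. Almonajed, M. Iskin and M. \"O. Oktel, ``Experimental signatures of bosonic pairing in a two-component Bose gas,'' arXiv:2607.03902.
\bibitem{MNO} A. Michelangeli, P. T. Nam and A. Olgiati, ``Ground state energy of mixture of Bose gases,'' arXiv:1803.05413.
\bibitem{Olivieri} M. Olivieri, ``A Lee-Huang-Yang type expansion for the thermodynamic energy density of a dilute mixture of Bose gases,'' arXiv:2505.15976.
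\bibitem{OAI} OpenAI, ``Ground-state condensation in the dilute hard-sphere gas'' and ``A density-uniform condensate bound for dilute Bose gases,'' preprints (2026), github.com/openai/math.
\bibitem{OAI2} OpenAI, ``Quantum depletion and momentum distribution in the dilute hard-sphere Bose gas,'' preprint (2026), github.com/openai/math.
\bibitem{Suto} A. S\"ut\H{o}, ``Bose-Einstein condensation of interacting bosons: A two-step proof,'' arXiv:2305.18959.
\bibitem{GN} J. Gavoret and P. Nozi\`eres, Ann. Phys. (N.Y.) {\bf 28}, 349 (1964).
\bibitem{PS} L. Pitaevskii and S. Stringari, J. Low Temp. Phys. {\bf 85}, 377 (1991).
\bibitem{Yang} C. N. Yang, Rev. Mod. Phys. {\bf 34}, 694 (1962).
\bibitem{Seiringer} See, for example, R. Seiringer, Commun. Math. Phys. {\bf 306}, 565 (2011).
\bibitem{Lieb} E. H. Lieb, Phys. Rev. Lett. {\bf 62}, 1201 (1989); for positive temperature, K. Kubo and T. Kishi, Phys. Rev. B {\bf 41}, 4866 (1990).
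\bibitem{BPP} I. Benjamini, R. Pemantle and Y. Peres, Ann. Probab. {\bf 26}, 1198 (1998).
\bibitem{PeresSly} Y. Peres and A. Sly, ``Rigidity and tolerance for perturbed lattices,'' arXiv:1409.4490.
\bibitem{Bolt} E. Bolthausen, Commun. Math. Phys. {\bf 123}, 529 (1989).
\end{thebibliography}
\end{document}
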